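\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\id}{{\rm id}}
\renewcommand{\phi}{\varphi}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thma}{The growth gap for one diffeomorphism}
\theoremstyle{remark}
\newtheorem*{que}{Question}
\numberwithin{equation}{section}

\title[The growth gap for groups]
{The sharp growth gap for groups of diffeomorphisms of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Groups of diffeomorphisms, growth sequences, theory of levels}

\begin{document}
\begin{abstract}
We extend the growth gap theorems of Polterovich--Sodin and Borichev
from one diffeomorphism to finitely generated groups, and find the exact
size of the gap in every smoothness class from $C^{1,1}$ to $C^\infty$.
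This answers a question of Borichev.
\end{abstract}
\maketitle

\section{\sc Main results}

Write a real number $r>1$ as $r=k+\beta$, with $k$ an integer and
$0<\beta\le1$. Let $\D^r$ be the group of increasing
$C^{k,\beta}$-diffeomorphisms of $[0,1]$, and let
$\D^\infty=\bigcap_r\D^r$. Thus $\D^2$ is the class $C^{1,1}$, which
contains $C^2$. A finite symmetric set $S\subset\D^r\setminus\{\id\}$
generates a group $G$, with word length $|h|$ and {\it growth sequence}
$$
\Gamma_n(S)=\max_{h\in G,\ |h|\le n}\ \max_{x\in[0,1]}h'(x).
$$
For one diffeomorphism $f$, let $\Gamma_n(f)$ be the larger of the maxima
of $(f^n)'$ and $(f^{-n})'$. Call $G$ {\it parabolic} if $h'(x)=1$ whenever
$h\in G$ and $h(x)=x$. If $G$ is not parabolic, then $\Gamma_n(S)$ clearly
grows exponentially. For cyclic groups the other case is well understood.

\begin{thma}[\cite{PS,B,W}]
Let $f$ be a $C^2$-diffeomorphism with $f'=1$ at all its fixed points.
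Then $\Gamma_n(f)=O(n^2)$. If also $f''=0$ at these points, then
$\Gamma_n(f)=o(n^2)$.
\end{thma}

A.~Borichev \cite{B} showed that the second estimate is optimal even for
$f\in\D^\infty$. L.~Dinamarca Opazo and A.~Navas \cite{DN} computed
$\lim\Gamma_n(f)/n^2$, and L.~Buhovsky and R.~Muraviev \cite{BM} treated
general moduli of continuity of $f'$. All these results concern a single
map. Borichev \cite[Question~2]{B} asked whether a gap persists for two
elements of $\D^\infty$: if $\log\Gamma_n(S)=o(n)$, can
$$
\limsup_{n\to\infty}\frac{\log\log\Gamma_n(S)}{\log n}
$$
be positive, or equal to $1$? We know of no earlier answer. We show that
this quantity vanishes, and we determine the fastest possible
subexponential growth. For $r\ge2$ let
$$
Q_r=\frac{r-1+\sqrt{(r-1)(r+3)}}2,\qquad\text{so that}\quad
Q_r^2=(r-1)(Q_r+1).
$$
In particular, $Q_2$ is the golden ratio.

\begin{thm}\label{t1}
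Let $S$ generate a parabolic group.
\begin{itemize}
\item[(A)] If $S\subset\D^r$, $2\le r<\infty$, then
$$
\log\Gamma_n(S)\le\frac2{\log Q_r}\log n\,\log\log n+O(\log n).
$$
\item[(B)] If $S\subset\D^\infty$, then
$\log\Gamma_n(S)=o(\log n\,\log\log n)$.
\end{itemize}
\end{thm}

Both parts are optimal, already for two generators.

\begin{thm}\label{t2}
{\rm (A)} For every $2\le r<\infty$ there is a parabolic group generated by
$S=\{f_0^{\pm1},f_1^{\pm1}\}\subset\D^r$ such that
$$
\log\Gamma_n(S)=\frac2{\log Q_r}\log n\,\log\log n+O(\log n).
$$
For integer $r$, the generators are $C^r$-smooth.

{\rm (B)} For every sequence of positive numbers $\e_n\to0$ there is a
parabolic group generated by $S=\{f_0^{\pm1},f_1^{\pm1}\}\subset\D^\infty$
such that $\log\Gamma_n(S)\ge\e_n\log n\,\log\log n$ for all large $n$.
\end{thm}

The polynomial estimates for one map belong to the same picture. A
{\it component} of $h\in G$ is a connected component of $\{x:h(x)\ne x\}$.
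The {\it depth} of $G$ is the supremum of the numbers $d$ for which there
are $d$ strictly nested components of elements of $G$. A nontrivial cyclic
group has depth $1$.

\begin{thm}\label{t3}
If $S\subset\D^2$ generates a parabolic group of finite depth $d\ge1$, then
$$
\Gamma_n(S)\le Cn^{2d-2}\max_{s\in S,\ m\le n}\Gamma_m(s)=O(n^{2d}).
$$
\end{thm}

Hence every upper estimate in \cite[Theorem~1]{B} extends to such groups.
For instance, $\Gamma_n(S)=o(n^{2d})$ if the generators are $C^2$-smooth
and their second derivatives vanish at their fixed points.

Below the class $\D^2$ we obtain a gap, but we do not determine its size.

\begin{thm}\label{t4}
If $S\subset\D^{1+\alpha}$, $0<\alpha\le1$, generates a parabolic group,
then $\log\Gamma_n(S)=O(n^{1/(1+\alpha)})$.
\end{thm}

\begin{que}
For $\alpha<1$, the optimal exponent for cyclic groups is $1-\alpha$
\cite[Theorem~4]{B}. Does it remain valid for all finitely generated groups?
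\end{que}

Our proof of Theorem~\ref{t1} surrounds a point by a nested sequence of
intervals. This is the hierarchy of levels of J.~Cantwell and L.~Conlon
\cite{CC}, which can be infinite for smooth groups, as in G.~Hector's
example \cite{H}. It was used by S.~Egashira \cite{E} to find the growth of
the number of $(n,\e)$-separated points for fixed $\e$. An estimate of
derivatives requires control of the levels at scales which shrink with $n$.
We show that each level contributes a factor $O(n^2)$. The main new point
is that the intervals of level $j$ have length at most $\exp(-cQ_r^j)$. This
comes from a Fibonacci-type recursion for the diameters and the systoles of
weighted Schreier graphs.

Section~\ref{s2} contains the proofs of Theorems~\ref{t1} and \ref{t3}. The
examples are built in Section~\ref{s3}. Theorem~\ref{t4} is proved in
Section~\ref{s4}, independently of the rest.

\section{\sc Proofs of Theorems~\ref{t1} and \ref{t3}}\label{s2}

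In this section $G\subset\D^r$ is parabolic, $2\le r<\infty$, $Q=Q_r$, and
$K$ is a Lipschitz constant for all $\log s'$, $s\in S$. The constants
$c,C$, and those implied by $\asymp$, depend only on $S$ and $r$. Put
$\Delta(h,W)=|hW|/|W|$ if $W$ is an interval, and $\Delta(h,W)=h'(W)$ if
$W$ is a point. In both cases
$$
\Delta(gh,W)=\Delta(g,hW)\Delta(h,W),\qquad
\Delta(h,W)=1\quad\text{if } hW=W.
$$

{\bf 2.1.} An open interval $J$ is a {\it block} if, for every $g\in G$,
either $gJ=J$ or $gJ\cap J=\emptyset$. The first two lemmas are versions of
standard facts on groups without crossed elements; see \cite{CC,N}.

\begin{lem}\label{l1}
Every component is a block. Any two components are disjoint or nested.
\end{lem}

\begin{proof}
Suppose that a component $U=(a,b)$ of $f$ is not a block. Then, for some
$g\in G$, it contains an endpoint of $gU$, say $g(a)$. We may assume that
$f<\id$ on $U$. Take $I=[a,b']$ with $g(a)<b'<b$. For large $m$, the maps
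$f^m$ and $gf^m$ send $I$ to disjoint subintervals of $I$. So $I$ has $2^n$
disjoint images under words of length $O(n)$, and $\Gamma_n(S)$ grows
exponentially. This contradicts Theorem~\ref{t4}.

If components $U_1,U_2$ of $g_1,g_2$ meet and are not nested, then each
contains an endpoint of the other. Then $g_2U_1$ differs from $U_1$ and
meets $U_1$, which is impossible.
\end{proof}

For a block $J$, let $X(J)$ be the graph whose vertices are the intervals
$gJ$, $g\in G$. For each vertex $I$ and each $s\in S$ it has an edge from
$I$ to $sI$, with label $s$ and length $|I|+|sI|$. The reverse edge has
label $s^{-1}$. A path with labels $s_1,\dots,s_m$ {\it spells}
$h=s_m\cdots s_1$, and we use the same letter for a path and the element it
spells. If the path starts at $I$ and has length $\mu$, the chain rule gives
\begin{equation}\label{dist}
\Bigl|\log\frac{h'(y)}{h'(z)}\Bigr|\le
K\mu\min\Bigl(1,e^{K\mu}\frac{|y-z|}{|I|}\Bigr),\qquad y,z\in I.
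\end{equation}
The vertices are disjoint intervals, so a simple path, closed or not, has
length at most $2$.

Choose a simple path $\gamma_I$ from $J$ to each vertex $I$, with
$\gamma_J$ trivial. The {\it basic loops} $\gamma_{sI}^{-1}s\gamma_I$ have
length at most $6$ and visit each vertex at most twice. Every $h\in G$ can
be written as
\begin{equation}\label{dec}
h=\gamma_{hJ}\,g,\qquad\text{where $g$ is a product of $|h|$ basic loops.}
\end{equation}
In particular, the basic loops generate the stabilizer $H$ of $J$.

\begin{lem}\label{l2}
Suppose that $H$ does not fix the point $x\in J$. Then there are an
$H$-invariant component $U$, $x\in U\subset J$, and a nonzero homomorphism
$\tau:H\to\R$ such that $\tau(g)>0$ if and only if $g>\id$ on $U$. The set
$F$ of the points of $U$ fixed by $H_0=\ker\tau$ is nonempty and
$H$-invariant.
\end{lem}

\begin{proof}
Consider the components of basic loops which contain $x$. If
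$U_1\subsetneq U_2$ are two of them, and $U_2$ is a component of $g$, then
$gU_1\subset U_2\setminus U_1$. By \eqref{dist},
$|U_2|\ge(1+e^{-6K})|U_1|$. Hence there is a maximal such component $U$,
say of $f$. If a basic loop $g$ did not preserve $U$, then $gU$ would be
disjoint from $U$, and a component of $g$ would contain $U\cup gU$. So $U$
is $H$-invariant.

Let $H_0$ be the set of elements of $H$ having a fixed point in $U$. Remove
from $U$ all components $V\subset U$ of elements of $H_0$, and call the
remainder $F$. Each $V$ is a proper subblock of $U$, so
$fV\cap V=\emptyset$. If $F$ were empty, finitely many $V$'s would cover the
closed interval between $x$ and $f(x)$. By Lemma~\ref{l1}, one of them would
cover it, a contradiction.

Thus $F\neq\emptyset$ is $H$-invariant, and $H_0$ is the normal subgroup
fixing $F$ pointwise. The quotient $H/H_0$ acts freely on $F$, and the
direction of motion gives it a bi-invariant order. This order is
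Archimedean, since the orbits in $U$ of an element outside $H_0$ tend to the
endpoints of $U$. By H\"older's theorem, an Archimedean ordered group is
isomorphic to an ordered subgroup of $\R$. This gives $\tau$.
\end{proof}

{\bf 2.2.} We keep the notation of Lemma~\ref{l2}. Part (A) of the next lemma
is a uniform version of the theorem of \cite{PS}, which we prove by the
method of \cite[Section~2]{B}. Part (B) is N.~Kopell's argument \cite{K}.

\begin{lem}\label{l3}
Let $f$ be a closed path at $J$ of length at most $6$, with $\tau(f)>0$.

{\rm (A)} We have $(f^m)'\le Cm^2$ on $U$ for every integer $m\ne0$.

{\rm (B)} Let $W$ be a point of $F$, or an open interval with endpoints in
$F$ such that $fW\cap W=\emptyset$. If $g\in H$ and $|\tau(g)|\le\tau(f)$,
then $\Delta(g,W)\asymp1$.
\end{lem}

\begin{proof}
Rescale $U$ to $(0,1)$. By \eqref{dist}, $\log f'$ is $C$-Lipschitz, and it
vanishes at $0$ and $1$. The images of $[f^{-1}z,f^2z]$ under the powers of
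$f$ have total length $3$. So all $f^m$ have uniformly bounded distortion on
every such interval.

(A) Extend $\phi=f-\id$ by zero to $\R$. It is nonnegative and has a
$C$-Lipschitz derivative. Hence $(\phi')^2\le2C\phi$, and $\sqrt\phi$ is
Lipschitz. Since $\phi(fy)\asymp\phi(y)$, we get
$|\phi(fy)^{-1/2}-\phi(y)^{-1/2}|\le C$ on $(0,1)$. Summing along the orbit
and using $\phi\le1$, we obtain
$$
(f^m)'(y)\asymp\frac{\phi(f^my)}{\phi(y)}\le(1+C|m|)^2.
$$

(B) Let $z$ be the left end of $W$. Both $W$ and $gW$ lie in
$[f^{-1}z,f^2z]$. The elements $gf^m$ and $f^mg$ differ by an element of
$H_0$, which preserves $W$. Therefore
$$
\Delta(g,W)=\Delta(g,f^mW)\,\frac{\Delta(f^m,W)}{\Delta(f^m,gW)}.
$$
The fraction is $\asymp1$, and $\Delta(g,f^mW)\to g'(1)=1$ as $m\to+\infty$.
\end{proof}

Suppose that $x\notin F$. Apply part (B) to the gap $W$ of $F$ containing
$x$, and to a basic loop $f$ with $\tau(f)>0$. The intervals $gW$ with
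$0\le\tau(g)\le\tau(f)$ have comparable lengths, and they are disjoint for
distinct values of $\tau(g)$. So $\tau(H)$ is discrete, and we normalize it
to be $\Z$.

The $H$-orbit of a point of $F$ is then an increasing sequence
$(z_a)_{a\in\Z}$. It cuts $U$ into blocks $W_a=(z_a,z_{a+1})$, with
$gW_a=W_{a+\tau(g)}$ for $g\in H$. Let $J^+$ be the one containing $x$. Its
stabilizer $H_0$ does not fix $x$. The vertices of $X(J^+)$ are the
intervals $\gamma_IW_a$, where $I$ is a vertex of $X(J)$ and $a\in\Z$. Put
$w_a=|W_a|/|J|$. By \eqref{dist} and Lemma~\ref{l3}(B),
\begin{equation}\label{comp}
|\gamma_IW_a|\asymp w_a|I|,\qquad
w_a\asymp w_b\quad\text{if }|a-b|\le\tau(f),
\end{equation}
where $f$ is any closed path at $J$ of length at most $6$. In particular,
$w_a\asymp w_{a+1}$.

\begin{lem}\label{l4}
Put $W=J^+$ if $x\notin F$, and $W=x$ if $x\in F$. Then
$\Delta(h,W)\le Cn^2\Delta(h,J)$ whenever $|h|\le n$.
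\end{lem}

\begin{proof}
Use \eqref{dec}. By \eqref{dist},
$\Delta(\gamma_{hJ},gW)\le C\Delta(h,J)$, so it remains to estimate
$\Delta(g,W)$. If $\tau(g)=0$, this number is $1$. Otherwise let $f$ have
the largest value of $\tau$ among the factors of $g$ and their inverses.
Then $g=f^mg_0$ with $|m|\le n$ and $|\tau(g_0)|\le\tau(f)$, and
Lemma~\ref{l3} gives $\Delta(g,W)\le Cn^2$.
\end{proof}

If $G$ fixes $x$, then $h'(x)=1$ for all $h\in G$. For any other $x$ we
define its {\it chain} by $J_0=(0,1)$ and $J_{j+1}=J_j^+$. We stop at $J_j$
if $x$ belongs to the corresponding set $F$.

\begin{proof}[{\bf 2.3.} Proof of Theorem~\rm\ref{t3}]
The components $U$ attached to the blocks of a chain are strictly nested, so
a chain has at most $d$ blocks. Apply Lemma~\ref{l4} to each of them. For
$J_0$ the basic loops are the generators, so in that step $n^2$ can be
replaced by $\max_{s\in S,\,m\le n}\Gamma_m(s)$.
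\end{proof}

{\bf 2.4.} We now estimate how fast a chain shrinks. A closed path $g$ at a
vertex $I$ of $X(J)$ is {\it essential} if
$\tau(\gamma_I^{-1}g\gamma_I)\ne0$. This number is the sum, over the edges
of the path, of the values of $\tau$ on the corresponding basic loops. Hence,
if an essential path is split into two closed paths, one of them is
essential.

For the graph $X(J_j)$, $j\ge1$, we introduce three numbers:
\begin{itemize}
\item $\ell_j$, the largest length of an interval $gJ_j$;
\item $D_j$, the supremum of the distances between vertices;
\item $\sigma_j$, the infimum of the lengths of essential closed paths.
\end{itemize}
Clearly $\ell_j\le D_j\le2$. By \eqref{comp}, each $\gamma_IW_a$ has a
neighbor in $I$ of comparable length. Therefore
\begin{equation}\label{geom}
\ell_j\le(1-c)^j.
\end{equation}
Fix an integer $M\ge\max(1,(r-2)(Q+1))$.

\begin{lem}\label{l5}
Let $j\ge1$, and let $g$ be a closed path of length $\mu\le6$ at a vertex
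$I$ of $X(J_j)$. Put $\delta(g)=\sup_{y\in I}|g(y)-y|/|I|$.
\begin{itemize}
\item[(A)] We have $\delta(g)\le C\mu$.
\item[(B)] If $g$ visits each vertex at most twice, then
$\delta(g)\le\omega(\ell_j)$, where $\omega$ depends only on $S$ and
$\omega(t)\to0$ as $t\to0$.
\item[(C)] If $\ell_j\le c$, then
$\delta(g)\le C\mu(\ell_j^{\,r-2}+\mu^M)$.
\end{itemize}
\end{lem}

\begin{proof}
Part (A) follows from \eqref{dist}. Let $s_1,\dots,s_m$ be the labels of
the path.

(B) We use the cross-ratio cocycle
$$
R(h;y,z)=\log\frac{h'(y)h'(z)(z-y)^2}{(h(z)-h(y))^2}.
$$
Let $u_s=\log s'$. The logarithm of the mean of $s'$ on $[y,z]$ differs from
the mean of $u_s$ by $O((z-y)^2)$. Integrating by parts, we get, for any
constant $\kappa$,
$$
R(s;y,z)=\int_y^z(u_s'(t)-\kappa)\frac{2t-y-z}{z-y}\,dt+O((z-y)^2).
$$
Take continuous functions $v_s$ with $\|u_s'-v_s\|_{L^1}<\e$. Sum the last
formula along the path, choosing for $\kappa$ a value of $v_s$ on the
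current vertex. Since the vertices are disjoint, for $y,z\in\bar I$ we obtain
$$
|R(g;y,z)|\le C\Bigl(\e+\ell_j+
\max_{s\in S}\max_{|t-t'|\le\ell_j}|v_s(t)-v_s(t')|\Bigr).
$$
Thus $|R|\le\omega=\omega(\ell_j)$, with $\omega$ as in the statement.
Rescale $I$ to $(0,1)$. As $g'(0)=1$, the ratio of $g'(z)/g(z)^2$ to $1/z^2$
lies between $e^{-\omega}$ and $e^{\omega}$. Integration over $[y,1]$ gives
the same bounds for the ratio of $1/g(y)-1$ to $1/y-1$. Hence
$|g(y)-y|\le\omega$.

(C) In the notation of the preceding level, $I=\gamma_{I'}W_a$. The element
$g$ fixes the $M+2$ points $\gamma_{I'}z_a,\dots,\gamma_{I'}z_{a+M+1}$,
which we call nodes. Let $V_0$ be their convex hull, and let
$V_t=s_tV_{t-1}$. By \eqref{comp}, the gaps between consecutive nodes are
comparable, and so are their images under any element of $G$. Therefore
$$
|V_0|\asymp|I|,\qquad |V_t|\le C\ell_j,\qquad \sum_t|V_t|\le C\mu.
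$$

Recall that $r=k+\beta$. Let $P_t$ be the polynomial of degree at most $k$
which agrees with $s_t$ at $k+1$ points of $V_{t-1}$, including both
endpoints. By Rolle's theorem,
$|(s_t-P_t)^{(i)}|\le C|V_{t-1}|^{r-i}$ on $V_{t-1}$ for $0\le i\le k$. So,
for small $\ell_j$, $P_t$ is a diffeomorphism of $V_{t-1}$ onto $V_t$, and
the derivatives of $\log P_t'$ up to order $M+1$ are bounded by $C$. The
map $s_m\cdots s_{t+1}$ has bounded distortion on $V_t$. Replacing the $s_t$
by the $P_t$ one at a time, we get on $V_0$
\begin{equation}\label{appr}
|g-P_m\cdots P_1|\le C\sum_t\frac{|V_0|}{|V_t|}|V_{t-1}|^r
\le C|V_0|\,\mu\ell_j^{\,r-2}.
\end{equation}

Rescale every $V_t$ to $[0,1]$. Let $\hat P_t$ be the rescaled maps, and let
$E_t=\hat P_t\circ\dots\circ\hat P_1$. We claim that
\begin{equation}\label{faa}
|E_t^{(i+1)}|\le C\mu^i,\qquad 0\le i\le M+1.
\end{equation}
For $i=0$ this is bounded distortion. Assume it for the smaller values of
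$i$. For $b\ge1$ we have
$|(\log\hat P_t')^{(b)}|\le C|V_{t-1}|^b\le C|V_{t-1}|\mu^{b-1}$. By Fa\`a
di Bruno's formula, the $i$-th derivative of $(\log\hat P_t')\circ E_{t-1}$
is a sum of terms bounded by $C|V_{t-1}|\mu^{b-1}\mu^{i-b}$, $1\le b\le i$.
Summing over $t$ gives $|(\log E_t')^{(i)}|\le C\mu^i$, and similarly for
lower orders. This implies \eqref{faa}.

By \eqref{appr}, $|E_m-\id|\le C\mu\ell_j^{\,r-2}$ at the $M+2$ rescaled
nodes, which are $c$-separated. Lagrange's interpolation formula and
\eqref{faa} give $|E_m-\id|\le C(\mu\ell_j^{\,r-2}+\mu^{M+1})$ on $[0,1]$.
One more application of \eqref{appr} finishes the proof.
\end{proof}

{\bf 2.5.} The next lemma is the main step.

\begin{lem}\label{l6}
Suppose that $j\ge1$ and that $J_{j+1}$ is defined. Then
\begin{equation}\label{small}
D_{j+1}\le C\sigma_j,\qquad \sigma_{j+1}\le C\omega(\ell_j).
\end{equation}
If moreover $\ell_j\le c$, then
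\begin{equation}\label{rec}
\ell_{j+1}\le C\ell_j\sigma_j(\ell_j^{\,r-2}+D_j^M),\qquad
\sigma_{j+1}\le CD_j\sigma_j(\ell_j^{\,r-2}+D_j^M).
\end{equation}
\end{lem}

\begin{proof}
We drop the index $j$. An essential closed path at $I$, or its reverse,
moves the left endpoint of $\gamma_IW_0$ at least to its right endpoint. So
$\sigma>0$ by Lemma~\ref{l5}(A) and \eqref{comp}. Choose a simple essential
closed path $f$ of length at most $2\sigma$. Replacing $J$ and $x$ by their
images under an element of $G$, we may assume that $f$ starts at $J$ and
that $q=\tau(f)>0$. Choose the simple paths $\gamma_I$ of length at most
$2D$. The basic loops then have length at most $6D$, whence $\sigma\le6D$.

Let $\Sigma$ consist of the basic loops and of $f^{\pm1}$. Put
$$
p=\sup_\Sigma\tau,\qquad \delta_0=\delta(f),\qquad
\delta_1=\sup_\Sigma\delta,\qquad L=D\delta_0+\sigma\delta_1.
$$
A loop $g\in\Sigma$ with $\tau(g)>0$ moves $z_a$ across $\tau(g)$ intervals,
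all comparable to $W_a$ by \eqref{comp}. Hence $p$ is finite, and
\begin{equation}\label{pq}
qw_a\le C\delta_0,\qquad pw_a\le C\delta_1,\qquad a\in\Z.
\end{equation}
In particular, $\ell_{j+1}\le C\ell\delta_0\le CL$.

Call $a$ the {\it height} of the vertex $\gamma_IW_a$ of $X(J^+)$. Along an
edge, the height changes by the value of $\tau$ on a basic loop, so by at
most $p$. By \eqref{dist}, a path of length $\mu\le6$ starting at $J$ lifts
to a path of length at most $C\mu w_a$ starting at $W_a$.
\smallskip

{\it Step 1. Two vertices with heights $a,b$, $|a-b|\le p$, are at distance
at most $CL$.}

Lifts of the paths $\gamma_I$ join these vertices to $W_a$ and $W_b$, and
have length at most $CD\delta_0$. Since $\tau(\Sigma)$ generates $\Z$, the
number $b-a$ is congruent modulo $q$ to a sum of fewer than $q$ elements of
$\tau(\Sigma)$. Start at $W_a$ and follow the corresponding loops one by
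one. After each of them, follow a power of $f$ which returns the height to
$[a,a+q)$. At the end, follow a power of $f$ which leads to $W_b$.

Each of these exponents is at most $p/q+1$ in absolute value, and each loop
starts at a height within $2p$ of $a$. By \eqref{comp} and \eqref{pq}, the
total length is at most
$$
Cw_a\bigl(qD+q(p/q+1)\sigma\bigr)\le Cw_a(qD+p\sigma)\le CL.
$$

{\it Step 2. We have $D_{j+1}\le C\sigma$.}

Starting at $W_a$ and repeating $f$ or $f^{-1}$, we can come within $q$ of
any prescribed height. These loops start at distinct heights, so their total
length is at most $C\sigma\sum_aw_a\le C\sigma$. By Step 1,
$D_{j+1}\le C(\sigma+L)$. Finally, $L\le C\sigma$, since
$\delta_0\le C\sigma$ by Lemma~\ref{l5}(A).
\smallskip

{\it Step 3. We have $\sigma_{j+1}\le CL$.}

Take an essential closed path in $X(J^+)$, of length $\mu$, and extend the
height affinely along its edges. By the intermediate value theorem, two
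points of the path which cut it into halves of equal length have the same
height. Move each of them along the path to a nearest vertex. Each moves by
at most $\ell_{j+1}$, and its height changes by at most $p/2$.

By Step 1, the two vertices are joined by a path of length at most $CL$.
This chord splits our path into two closed paths, and one of them is
essential. Hence $\sigma_{j+1}\le\mu/2+2\ell_{j+1}+CL$. It remains to let
$\mu$ tend to $\sigma_{j+1}$.
\smallskip

By Lemma~\ref{l5}(B), $L\le C\omega(\ell)$, which proves \eqref{small}. If
$\ell\le c$, then Lemma~\ref{l5}(C) and the inequality $\sigma\le6D$ give
$$
\delta_0\le C\sigma(\ell^{r-2}+D^M),\qquad
\delta_1\le CD(\ell^{r-2}+D^M).
$$
Together with $\ell_{j+1}\le C\ell\delta_0$ and Step 3, this proves
\eqref{rec}.
\end{proof}

\begin{proof}[{\bf 2.6.} Proof of Theorem~\rm\ref{t1}]
(A) Let $y_j$ be the largest real number such that
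$$
\ell_j\le e^{-(Q+1)y_j},\qquad \sigma_j\le e^{-Qy_j},\qquad D_j\le e^{-y_j}.
$$
By \eqref{geom} and \eqref{small}, $y_j$ is bounded below by a sequence
which tends to infinity and does not depend on the chain. For large $j$, the
choice of $M$ gives $\ell_j^{\,r-2}+D_j^M\le2e^{-(r-2)(Q+1)y_j}$. Since
$(r-1)(Q+1)=Q^2$, Lemma~\ref{l6} yields
$$
\ell_{j+1}\le Ce^{-(Q+1)Qy_j},\qquad \sigma_{j+1}\le Ce^{-Q^2y_j},\qquad
D_{j+1}\le Ce^{-Qy_j}.
$$
Thus $y_{j+1}\ge Qy_j-C$. Consequently there is $j_0$, independent of the
chain, such that
$$
\ell_j\le\exp(-Q^{j-j_0}),\qquad j\ge j_0.
$$

Let $n\ge3$ and $|h|\le n$, and put
$j=j_0+\lceil\log\log n/\log Q\rceil$. If the chain of $x$ stops before
$J_j$, then $h'(x)\le(Cn^2)^j$ by Lemma~\ref{l4}. Otherwise
$\ell_j\le1/n$, so a shortest word for $h$ gives a path of length at most
$2$ in $X(J_j)$. By \eqref{dist} and Lemma~\ref{l4},
$$
h'(x)\le e^{2K}\Delta(h,J_j)\le e^{2K}(Cn^2)^j.
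$$
This proves (A). Part (B) follows because $Q_r\to\infty$ as $r\to\infty$.
\end{proof}

\section{\sc Proof of Theorem~\ref{t2}}\label{s3}

We first make two generators act on sequences of numbers, and then realize
this action on nested intervals. The construction depends on integers
$N_j\ge4$, $j\ge0$, which are chosen in 3.4.

{\bf 3.1.} Let $\chi_j$ be the indicator function of $\{0,N_j\}$. Let
$\psi_j$ equal $0$ on $(-\infty,1]$, equal $1$ on $[N_j-1,\infty)$, and be
affine in between. For a real sequence $\eta=(\eta_0,\eta_1,\dots)$, put
$c_0=1$, $c_1=\chi_0(\eta_0)$, and
$$
c_j=\chi_{j-1}(\eta_{j-1})
\bigl[\psi_{j-2}(\eta_{j-2}+c_{j-2})-\psi_{j-2}(\eta_{j-2})\bigr],
\qquad j\ge2.
$$
The number $c_j=c_j(\eta)$ depends only on $\eta_0,\dots,\eta_{j-1}$. Below,
all congruences are modulo $2$. By induction,
\begin{gather}
0\le c_j\le\prod_{i<j,\ i\equiv j}\frac2{N_i},\label{cj}\\
c_j\ne0\quad\Longrightarrow\quad
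0\le\eta_i\le N_i\ \text{ for all } i<j.\label{box}
\end{gather}

For $\nu=0,1$, let $A_\nu$ add $c_j(\eta)$ to $\eta_j$ for all
$j\equiv\nu$, and leave the other coordinates unchanged. These maps are
triangular, hence bijective. If $\partial$ denotes the increment under one
of the maps $A_0^{\pm1},A_1^{\pm1}$, then
\begin{equation}\label{rule}
\partial\eta_j=\chi_{j-1}(\eta_{j-1})\,
\partial\bigl(\psi_{j-2}(\eta_{j-2})\bigr),\qquad j\ge2.
\end{equation}

Let $\Omega_j$ be the set of $(\eta_0,\dots,\eta_{j-1})$ such that
$\eta_i\in\Z$ for $i=0,1$, and
$$
\eta_i-\chi_{i-1}(\eta_{i-1})\psi_{i-2}(\eta_{i-2})\in\Z,\qquad 2\le i<j.
$$
This set is invariant under $A_\nu^{\pm1}$. Indeed, for $\nu\equiv i$ the
last expression does not change. For $\nu\not\equiv i$ it can change only
through $\eta_{i-1}$. This requires $\eta_{i-2}\in\{0,N_{i-2}\}$, and then
the change is an integer.

{\bf 3.2.} Define the words
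$$
T_0=A_0,\qquad T_1=A_1,\qquad
T_j=T_{j-1}^{-1}T_{j-2}^{-N_{j-2}}T_{j-1}T_{j-2}^{N_{j-2}}.
$$
By induction, the length of $T_j$ is at most $\Pi_j=\prod_{i<j}N_i$.

\begin{lem}\label{l7}
Suppose that $\eta_i=0$ for $i\le j-2$, and that
$\eta_{j-1}\in\{0,N_{j-1}\}$ if $j\ge1$. Then $T_j$ restores
$\eta_0,\dots,\eta_{j-1}$ and adds $1$ to $\eta_j$. While its letters are
applied, $\eta_{j-1}$ and $\eta_j$ stay within $1$ of their initial values,
and $\eta_{j+1}$ does not move.
\end{lem}

By triangularity, $T_j^{-1}$ then subtracts $1$ from $\eta_j$, running
through such a motion backwards.

\begin{proof}
The cases $j=0,1$ are clear. Let $j\ge2$, and let $a$ be the initial value
of $\eta_{j-1}$. We follow the four factors of $T_j$ from right to left,
using the induction hypothesis.

The first factor takes $\eta_{j-2}$ from $0$ to $N_{j-2}$ without moving
$\eta_{j-1}$. By \eqref{rule}, $\eta_j-\psi_{j-2}(\eta_{j-2})$ stays
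constant, so $\eta_j$ gains $1$ and stays in the required range. The second
factor takes $\eta_{j-1}$ to $a+1$ without moving $\eta_j$. The third
returns $\eta_{j-2}$ to $0$ without moving $\eta_{j-1}$; since
$\chi_{j-1}(a+1)=0$, it does not move $\eta_j$ either. The fourth returns
$\eta_{j-1}$ to $a$ without moving $\eta_j$.

Throughout, $|\eta_{j-1}-a|\le1$. So $\psi_{j-1}(\eta_{j-1})$ is constant,
and $\eta_{j+1}$ does not move.
\end{proof}

Suppose that $\eta_0=\dots=\eta_j=0$ and apply $T_j^{-m}$, $m\ge1$. Then
$\psi_j(\eta_j)$ remains zero. Hence $\eta_{j+1}$ and $\eta_{j+2}$ do not
move, and by \eqref{rule} no later coordinate does. Therefore
\begin{equation}\label{word}
T_0^{-m_0}\cdots T_{d-1}^{-m_{d-1}}(0,0,\dots)
=(-m_0,\dots,-m_{d-1},0,\dots).
\end{equation}

{\bf 3.3.} We work on $[-5,5]$ instead of $[0,1]$. Fix $Y\in C^\infty(\R)$
supported in $[-5,5]$, with $0\le Y\le1$, such that $Y=1$ on $[-3,3]$,
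$Y>0$ on $(-4,3]$, and $Y(y)=(y+4)^2$ near $-4$. Its flow $\Psi^t$ has
derivative $1$ at all fixed points. On $[-1,1]$ we have
$(\Psi^t)'=Y\circ\Psi^t$, whence
\begin{equation}\label{flow}
(\Psi^{\pm t})'\le1,\qquad (\Psi^{-t})'\le Ct^{-2}
\qquad\text{on }[-1,1],\quad t>0.
\end{equation}
Put $l_0=1$, $l_{j+1}=l_j/(20N_j)$, and
$$
V_j=[-5l_j,5l_j],\qquad \Psi_j^t(y)=l_j\Psi^{t/N_j}(y/l_j),\qquad
\Phi_\eta=\Psi_0^{\eta_0}\circ\dots\circ\Psi_{j-1}^{\eta_{j-1}}
$$
for $\eta\in\Omega_j$. If $|t|\le2N_j$, then $\Psi_j^t$ translates $V_{j+1}$
by $2t|V_{j+1}|$. So the intervals $\Psi_j^aV_{j+1}\subset V_j$, $a\in\Z$,
are disjoint. It follows that the {\it intervals of level $j$}, that is,
$\Phi_\eta V_j$ with $\eta\in\Omega_j$, are disjoint. By \eqref{flow}, their
lengths are at most $|V_j|$.

Let $u_j$ equal $\Phi_\eta\Psi_j^{c_j(\eta)}\Phi_\eta^{-1}$ on each interval
$\Phi_\eta V_j$, and the identity elsewhere. By \eqref{box}, $c_j(\eta)\ne0$
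for only finitely many $\eta\in\Omega_j$, and for these $\Phi_\eta$ is a
translation on $V_j$. So $u_j$ is a $C^\infty$-diffeomorphism, and
$$
\|u_j-\id\|_{C^{k,\beta}}\le C_rb_j,\qquad
b_j=l_j^{1-r}\,\frac{\max c_j}{N_j}.
$$
By \eqref{cj},
\begin{equation}\label{bj}
\log b_j\le(r-1)\sum_{i<j}\log N_i-\sum_{i\le j,\ i\equiv j}\log N_i+O(j).
\end{equation}

Assume that $\sum b_j<\infty$. Let
$f_{\nu,j}=u_\nu\circ u_{\nu+2}\circ\cdots$, where the composition is taken
over the indices less than $j$. By induction on $j$,
\begin{equation}\label{equiv}
f_{\nu,j}\circ\Phi_\eta=\Phi_{A_\nu\eta}\quad\text{on }V_j,
\qquad\eta\in\Omega_j.
\end{equation}
By \eqref{box}, $f_{\nu,j}$ is a translation on every interval of level $j$
on which $u_j\ne\id$. Hence $f_{\nu,j+1}-f_{\nu,j}=u_j-\id$ for
$j\equiv\nu$, and the maps $f_{\nu,j}$ converge in $C^{k,\beta}$ to
$$
f_\nu=\id+\sum_{j\equiv\nu}(u_j-\id).
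$$
Since $f_\nu'\ge\prod_{j\equiv\nu}\min u_j'>0$, this is a diffeomorphism.
For integer $r$, the convergence of these smooth maps holds in $C^r$. Each
$u_i$ with $i\ge j$ preserves all intervals of level $j$. So $f_\nu$ maps
$\Phi_\eta V_j$ onto $\Phi_{A_\nu\eta}V_j$.

The group generated by $S=\{f_0^{\pm1},f_1^{\pm1}\}$ is parabolic. Indeed,
let $h(x)=x$. If $x$ lies in intervals of all levels, then $h$ preserves
these intervals. Their lengths tend to zero, so $h'(x)=1$. Otherwise, let
$\Phi_\eta V_j$ be the last such interval. Outside the intervals of level
$j+1$, the maps $f_\nu$ and $f_{\nu,j+1}$ have the same values and
derivatives. By \eqref{equiv}, $h$ has at $x$ the value and the derivative
of $\Phi_\eta\Psi_j^t\Phi_\eta^{-1}$ for some $t$. Again $h'(x)=1$.

{\bf 3.4.} Let $n$ be large, and let $d$ be the largest integer with
$\Pi_d\le\sqrt n$. Put $m_j=\lfloor n/(d\Pi_j)\rfloor$. The word in
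\eqref{word} has length at most $n$. Let $h$ be the same word in $f_0,f_1$.
By \eqref{flow},
$$
\frac1{\Gamma_n(S)}\le\frac{|hV_d|}{|V_d|}\le
\prod_{j<d}C\Bigl(\frac{N_j}{m_j}\Bigr)^2\le
\prod_{j=1}^{d}\Bigl(\frac{Cd\,\Pi_j}{n}\Bigr)^2.
$$
For both choices of $N_j$ below, we have $d=O(\log\log n)$ and
$\sum_{j\le d}\log\Pi_j=O(\log\Pi_d)$. Therefore
\begin{equation}\label{low}
\log\Gamma_n(S)\ge2d\log n-O(\log n).
\end{equation}

(A) Let $Q=Q_r$ and $N_j=4+\lfloor\exp(Q^j-j)\rfloor$. Then \eqref{bj} becomes
$$
\log b_j\le\Bigl(\frac{r-1}{Q-1}-\frac{Q^2}{Q^2-1}\Bigr)Q^j
-\frac{2r-3}4\,j^2+O(j).
$$
The coefficient of $Q^j$ vanishes, so $\sum b_j<\infty$. Since
$\log\Pi_j\asymp Q^j$ for $j\ge1$, we have $d=\log\log n/\log Q+O(1)$. Now
\eqref{low} and Theorem~\ref{t1} give the assertion.

(B) Choose a nondecreasing sequence of integers $q_n\ge2$, tending to
infinity, such that
$$
\log q_n\le\min\bigl(1/\e_n,\sqrt{\log\log n}\bigr)
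$$
for large $n$. Put $N_j=2^{q_0q_1\cdots q_j}$. Then
$\sum_{i<j}\log N_i\le2q_j^{-1}\log N_j$. By \eqref{bj}, $\sum b_j<\infty$
for every $r$, and so $f_0,f_1$ are $C^\infty$-smooth. By the maximality of
$d$,
$$
\tfrac12\log n<\log\Pi_{d+1}\le2q_n^{d+1}.
$$
Hence $d\ge\log\log n/\log q_n-O(1)$. For large $n$, \eqref{low} gives
$$
\log\Gamma_n(S)\ge\frac{\log n\,\log\log n}{\log q_n}
\ge\e_n\log n\,\log\log n.
$$
Theorem~\ref{t2} is proved.

\section{\sc Proof of Theorem~\ref{t4}}\label{s4}

We use the familiar closing argument at hyperbolic times (see \cite{HL} for
pseudogroups on the line, and \cite{A} for a quantitative form on surfaces).
Choose $K$ such that $|\log s'|\le K$ and
$|\log s'(y)-\log s'(z)|\le K|y-z|^\alpha$ for all $s\in S$.

Let $h_t=s_t\cdots s_1$ and $x_t=h_t(x)$, and suppose that
$\Lambda=\log h_n'(x)>0$. Put $\lambda=\Lambda/(2n)\le K$ and
$a_t=\log h_t'(x)-\lambda t$. For each integer $i$ with
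$1\le i\le\Lambda/(2K+6)$, let $t_i$ be the first time at which
$a_t\ge i(K+3)$. Since $a_{t+1}-a_t\le K$, we have $a_{t_j}-a_{t_i}\ge3$ for
$i<j$. Moreover,
$$
(h_th_{t_j}^{-1})'(x_{t_j})\le e^{-\lambda(t_j-t)},\qquad 0\le t\le t_j.
$$

Let $\rho=c\lambda^{1/\alpha}$, where $c=c(K,\alpha)$ is so small that
$K\sum_{m\ge0}(e^{1-\lambda m}\rho)^\alpha\le1$. Let $I_j$ be the closed
$\rho$-neighborhood of $x_{t_j}$ in $[0,1]$. By downward induction on $t$,
the function $\log(h_th_{t_j}^{-1})'$ differs on $I_j$ by at most $1$ from
its value at $x_{t_j}$.

For $i<j$, the map $h_{t_i}h_{t_j}^{-1}$ thus has derivative at most
$e^{-2}$ on $I_j$. If $|x_{t_i}-x_{t_j}|\le\rho/2$, it sends $I_j$ into
itself, and so has a fixed point with derivative less than $1$. This is
impossible in a parabolic group. Hence the points $x_{t_i}$ are
$\rho/2$-separated, and
$$
\Lambda\le C+\frac C\rho\le C+C\Bigl(\frac n\Lambda\Bigr)^{1/\alpha}.
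$$
It follows that $\Lambda\le Cn^{1/(1+\alpha)}$, as required.

\end{document}
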